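\documentclass[a4paper, 12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setenumerate{label=(\roman*)}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hyp}{{}_2F_1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Isom}{Isom}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theoremAbs}{Theorem}
\newtheorem{corollaryAbs}[theoremAbs]{Corollary}

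\begin{document}

\title[Isospectral 3-manifolds with geodesic boundary]
{Isospectral hyperbolic 3-manifolds with geodesic boundary are commensurable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two compact hyperbolic $3$-manifolds with non-empty totally geodesic boundary are commensurable if they have the same complex length spectrum, or the same resonances.
No arithmeticity or genericity is assumed.
\end{abstract}
\maketitle

Let $M$ be a compact, connected, orientable hyperbolic $3$-manifold whose boundary is non-empty and totally geodesic.
It is the convex core of a complete manifold $X=\Lambda\backslash\HH^3$ of infinite volume.
Two spectra are attached to it.
The \emph{complex length spectrum} lists the lengths and rotation angles of the closed geodesics.
The \emph{resonances} are the poles of the meromorphic continuation of $(\Delta_X-s(2-s))^{-1}$ (see \cite{MM}), and they take the place of the Laplace eigenvalues of a closed manifold.
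Both are counted with multiplicity.

The constructions of Vign\'eras \cite{Vi} and Sunada \cite{Su} show that spectra do not determine a hyperbolic manifold up to isometry; for $3$-manifolds of infinite volume see Brooks, Gornet and Perry \cite{BGP}.
The pairs obtained in this way have a common finite cover, and it is a long-standing question whether isospectral hyperbolic surfaces and $3$-manifolds must be commensurable (see the survey \cite{R2}).
For arithmetic ones the answer is yes, by Reid \cite{R1} and by Chinburg, Hamilton, Long and Reid \cite{CHLR}.
Prasad and Rapinchuk \cite{PR} studied general arithmetic locally symmetric spaces.

These arguments recover a number field and an algebraic group from the spectrum, and such data characterize a commensurability class only in the arithmetic case.
Outside that case, Futer and Millichap \cite{FM} found non-commensurable $3$-manifolds that share arbitrarily long initial parts of their spectra.
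In infinite volume the general results we know of are finiteness theorems.
Borthwick, Judge and Perry \cite{BJP} proved that either spectrum determines a geometrically finite surface up to finitely many possibilities.
Courtois and Kim \cite{CK} proved finiteness for convex cocompact $3$-manifolds with given homotopy type and given real length spectrum.

Here we answer the commensurability question for all compact $3$-manifolds with geodesic boundary.

\begin{theoremAbs}\label{th:main}
Let $M_1$ and $M_2$ be compact, connected, orientable hyperbolic $3$-manifolds with non-empty totally geodesic boundary.
Assume that they have the same complex length spectrum, or the same resonances.
Then they are finite covers, of the same degree, of one hyperbolic orbifold with geodesic boundary.
In particular they are commensurable and have the same volume.
Moreover, the surfaces $\partial M_1$ and $\partial M_2$ have the same Laplace spectrum.
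\end{theoremAbs}

The orbifold is the quotient of the universal cover by its full isometry group.
This gives a rigidity statement.

\begin{corollaryAbs}\label{cor:rigid}
Suppose that every isometry of the universal cover of $M$ is a deck transformation.
Then either spectrum determines $M$ up to isometry among the manifolds of Theorem \ref{th:main}.
\end{corollaryAbs}

The proof uses the functional equation $S(s)S(2-s)=1$ of the scattering operator over and over.
For $\re s>2$, the operator $S(s)$ is an explicit term plus a sum over the geodesic arcs that join the boundary to itself.
Its inverse is therefore a sum over chains of such arcs, and powers of $\sin\pi s$ keep track of the number of links.
An identity for $S(s)$ continues analytically to $S(2-s)$, where it turns into an identity for chains with one more link.
By induction we recover every finite configuration of boundary planes in the universal cover.

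Section \ref{sec:scattering} computes $S(s)$ and draws a first identity from the spectrum.
Section \ref{sec:separation} contains a uniqueness lemma which splits such identities into their individual terms.
The induction and the proof of Theorem \ref{th:main} are in Section \ref{sec:comm}, and Section \ref{sec:gen} lists what the method leaves open.

\section{Background and scattering}\label{sec:scattering}

\subsection{Background}\label{sec:background}
We use the hyperboloid model $\HH^3\subset\R^{3,1}$, with Lorentzian product $\la\cdot,\cdot\ra$.
Let $\Sigma=\partial M$, let $\widetilde M\subset\HH^3$ be the universal cover of $M$, and let $\calP$ be the set of outward unit normals of its boundary planes.
The set $\calP$ is closed and discrete, and it spans $\R^{3,1}$ because $\Lambda$ acts irreducibly.
For $e\in\calP$, the plane $R_e=e^\perp\cap\HH^3$ cuts off an open disc $\Omega_e$ at infinity.
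These discs are disjoint.
Their union is the domain of discontinuity of $\Lambda$, which is dense in the sphere.
As $y$ runs over $R_e$, the null vectors $y+e$ represent the points of $\Omega_e$, and the null vectors $y-e$ those of the opposite disc.

For $e\ne e'$ we have $\la e,e'\ra=-\cosh\ell$, where $\ell>0$ is the length of the common perpendicular of $R_e$ and $R_{e'}$.
The $\Lambda$-orbits of such ordered pairs are the oriented \emph{orthogeodesics} of $M$.
Only finitely many of them have length below a given bound.
For $y\in R_e$ put
\begin{equation}\label{eq:theta}
w_{e'}(y)=\frac{-1}{\la y+e,e'\ra},\qquad \Theta_{e'}(y)=w_{e'}(y)\,(y+e)+e'\in R_{e'}.
\end{equation}
Thus $\Theta_{e'}(y)$ is the orthogonal projection to $R_{e'}$ of the ideal point $y+e$.
Differentiation shows that $\Theta_{e'}$ is conformal, with scale factor $w_{e'}$.
Let $r$ and $r'$ be the distances from $y$ and from $\Theta_{e'}(y)$ to the respective feet of the common perpendicular.
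Then $\la y,e'\ra=-\sinh\ell\cosh r$ and $\la\Theta_{e'}(y),e\ra=-\sinh\ell\cosh r'$, whence
\begin{equation}\label{eq:w}
w_{e'}(y)=(\cosh\ell+\sinh\ell\cosh r)^{-1}=\cosh\ell-\sinh\ell\cosh r' .
\end{equation}
The disc $\Theta_{e'}(R_e)$ is the \emph{shadow} of $R_e$, as in the work of Basmajian \cite{Ba}.
The shadows on $R_{e'}$ are pairwise disjoint, so they project to disjoint embedded discs in $\Sigma$.

We identify functions on $\Sigma$ with invariant functions on $\partial\widetilde M$, and write $(f,g)=\int_\Sigma fg$ for the bilinear pairing.
For $\re s\ge2$ define $T=T(s)$ by
\[
(Tf)(\Theta_{e'}(y))=w_{e'}(y)^{s-2}f(y),
\]
and $Tf=0$ outside the shadows.
Equivalently,
\begin{equation}\label{eq:T}
(Tf,g)=\Big(f,\ \sum_{e'}w_{e'}^s\cdot g\circ\Theta_{e'}\Big),
\end{equation}
where on $R_e$ the sum runs over $e'\neq e$.
The derivatives of any given positive order of $\log w_{e'}$ and of $\Theta_{e'}$ are bounded independently of $e'$, by \eqref{eq:w} and the Cauchy estimates.
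The integral of $\sum w_{e'}^2$ is the total area of the shadows, hence finite, and so this sum is a bounded function.
It follows that $T(s)$ is bounded on $L^2(\Sigma)$, with norm tending to $0$ as $\re s\to\infty$.
It also follows that for smooth $g$ the series in \eqref{eq:T} converges with all its derivatives.
Hence \eqref{eq:T} defines $Tf$ for every distribution $f$.

Write the eigenvalues of the Laplacian $\Delta$ of $\Sigma$ as $\frac14+\lambda^2$, with $\lambda\in[0,\infty)\cup i(0,\frac12]$, and let $P_\lambda$ be the eigenprojections.
Then $P=P_{i/2}$ is the projection onto the space $L$ of locally constant functions.
Let $\iota$ be the inclusion of $L$ in $C^\infty(\Sigma)$.
Throughout the paper we set
\[
a=\tfrac12+i\lambda,\qquad b=\tfrac12-i\lambda,\qquad \eps=\sin\pi s,
\]
\[
C=\sum_\lambda\cosh(\pi\lambda)P_\lambda,\qquad \Psi=\sum_{\lambda\ne i/2}\frac{P_\lambda}{\cosh\pi\lambda}.
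\]
The kernel of $C$ is $L$, the operator $\Psi$ is smoothing, and $C\Psi=1-P$.

In the variable $\xi=\sinh^2(r/2)$, the radial area element of the hyperbolic plane is $4\pi\,d\xi$ and the spherical function is
\begin{equation}\label{eq:phi}
\varphi_\lambda(\xi)=\hyp(a,b;1;-\xi)=\frac1\pi\int_0^\pi(\cosh r+\sinh r\cos\theta)^{-a}\,d\theta .
\end{equation}
We have $|\varphi_\lambda|\le1$ on $[0,\infty)$.
With $x_\ell=1/(e^{2\ell}-1)$, we need the two classical integrals
\begin{align}
K(s,\lambda)&=(s-1)\int_0^\infty(1+\xi)^{-s}\varphi_\lambda(\xi)\,d\xi=\frac{\Gamma(s-a)\Gamma(s-b)}{\Gamma(s)\Gamma(s-1)},\label{eq:K}\\
H_\ell(s,\lambda)&=(s-1)\int_0^1u^{s-2}\varphi_\lambda(x_\ell(1-u))\,du=\hyp(a,b;s;-x_\ell).\label{eq:H}
\end{align}
Both equal $1$ for $\lambda=i/2$.
The operator $K=\sum_\lambda K(s,\lambda)P_\lambda$ is given on each boundary plane by the kernel $\frac{s-1}{4\pi}\cosh^{-2s}(d(x,y)/2)$.

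Finally, for $f\in L$ let $F_\ell f$ be the atomic measure
\[
F_\ell f=\frac{4\pi}{1-e^{-2\ell}}\sum_t f(t^-)\,\delta_{t^+},
\]
where $t$ runs over the oriented orthogeodesics of length $\ell$, from $t^-$ to $t^+$.
The finiteness of the area of the shadows says that $\sum_\ell e^{-2\ell}F_\ell1$ has finite mass.

\begin{lemma}\label{lem:T}
Let $\re s>2$.
\begin{enumerate}
\item If $g$ is smooth, then $KTg$ is smooth, and $(v,KTg)=(Tv,Kg)$ for every distribution $v$.
\item $P_\lambda T\iota=(s-1)^{-1}\sum_\ell e^{-s\ell}H_\ell(s,\lambda)P_\lambda F_\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $x\in R_{e'}$ and $y\in R_e$, formula \eqref{eq:theta} gives
\[
w_{e'}(y)^{-1}\cosh^2\big(d(x,\Theta_{e'}(y))/2\big)=-\tfrac12\la x+e',y+e\ra .
\]
The right hand side is symmetric in $(x,e')$ and $(y,e)$.
Therefore $(KTg)(x)=\sum_{e\ne e'}w_e(x)^s(Kg)(\Theta_e(x))$, which proves (i).

Let $f\in L$.
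By \eqref{eq:w}, on the shadow centred at $t^+$ the function $Tf$ equals $f(t^-)\big(2\sinh\ell\,(x_\ell-\xi)\big)^{s-2}$, where $0\le\xi<x_\ell$.
The mean of an eigenfunction over a circle about $t^+$ is $\varphi_\lambda(\xi)$ times its value at $t^+$.
Thus (ii) follows from \eqref{eq:H}.
\end{proof}

\subsection{The scattering operator}
The manifold $X$ is obtained from $M$ by attaching $[0,\infty)\times\Sigma$ with the metric $dr^2+\cosh^2r\,g_\Sigma$.
Put $\rho=e^{-r}$.
For generic $s$ with $\re s>1$ and for $f\in C^\infty(\Sigma)$, the equation $\Delta_Xu=s(2-s)u$ has a unique solution of the form $\rho^{2-s}f_1+\rho^sf_2$, with $f_1,f_2$ smooth up to $\rho=0$ and $f_1|_{\rho=0}=f$.
The \emph{scattering operator} is $S(s)f=f_2|_{\rho=0}$.
It continues meromorphically to $\C$ and satisfies $S(2-s)S(s)=1$ (see \cite{GrZ}).

We compare $X$ with the Fuchsian manifold $Y=\R\times\Sigma$, whose metric is given by the same formula.
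On the range of $P_\lambda$, the substitution $u=v/\cosh r$ turns the eigenvalue equation of $Y$ into
\[
-v''+(\tfrac14+\lambda^2)\cosh^{-2}(r)\,v+(s-1)^2v=0 .
\]
One solution is $v(r)=e^{(s-1)r}\,\hyp(a,b;s;(1+\tanh r)/2)$.
By Gauss's connection formula, the coefficients of $e^{(s-1)r}$ and $e^{(1-s)r}$ in its expansion at $+\infty$ are $1/K(s,\lambda)$ and $\cosh(\pi\lambda)/\eps$.
Hence, with one block for each side of $Y$,
\begin{equation}\label{eq:SY}
S_Y(s)=K\begin{pmatrix}C/\eps&1\\1&C/\eps\end{pmatrix}.
\end{equation}
The Wronskian of $v(r)$ and $v(-r)$ is $\pm2(s-1)/K(s,\lambda)$.
So the non-integer resonances of $Y$, listed with multiplicity, are the numbers $\frac12\pm i\lambda-N$, where $N\ge0$ and $\lambda\ne i/2$ runs over the spectrum of $\Sigma$ with multiplicity.

\begin{lemma}\label{lem:S}
For $\re s>2$ we have $S(s)=K\,(C/\eps+T)$.
\end{lemma}
\begin{proof}
Given $f$, let $\tilde f$ be the function on the future light cone which is homogeneous of degree $s-2$, vanishes over the limit set, and satisfies $\tilde f(y+e)=f(y)$ for $e\in\calP$ and $y\in R_e$.
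Fix $e'$.
By \eqref{eq:theta} and homogeneity,
\[
\tilde f(x+e')=f(x),\qquad\tilde f(x-e')=(Tf)(x)\qquad(x\in R_{e'}).
\]
In particular $\tilde f$ is bounded on a round section $S^2$ of the cone.
Its Poisson transform $z\mapsto\int_{S^2}(-\la z,\eta\ra)^{-s}\tilde f(\eta)\,d\eta$ is a $\Lambda$-invariant eigenfunction.
Up to a factor depending only on $s$, it is the lift of the solution $u$ that defines $S(s)f$.
By the displayed equalities, the same integral is the Poisson transform of the data $(f,Tf)$ on the component of $Y$ that corresponds to $e'$.
Near $\Omega_{e'}$ the second datum enters through a smooth kernel, so it does not matter that $Tf$ is merely bounded.
The first row of \eqref{eq:SY} gives the result.
\end{proof}

Let $\Phi(s)=PS(s)\iota\in\End(L)$.
This matrix is meromorphic on $\C$, and for $\re s>2$ it is
\begin{equation}\label{eq:Phi}
\Phi(s)=PT\iota=(s-1)^{-1}\sum_\ell e^{-s\ell}PF_\ell .
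\end{equation}
It is symmetric, since orthogeodesics can be reversed.
For $\re s$ large and $|\im s|\le1$ we may also define
\[
U(s)=(1+\eps\Psi T)^{-1}\iota,\qquad G(s)=PTU(s)\in\End(L).
\]
These are holomorphic in $s$, and
\begin{equation}\label{eq:UG}
U=\iota-\eps\Psi TU,\qquad G=\Phi-\eps PT\Psi TU .
\end{equation}
In particular $U=\iota$ and $G=\Phi$ at large integers.

\begin{lemma}\label{lem:inverse}
We have $S(2-s)\iota\,G(s)=U(s)$ and $\Phi(2-s)G(s)=1$.
Moreover, in a right half-plane $\Phi(s)$ is invertible and there is an absolutely convergent expansion
\[
\Phi(s)^{-1}=(s-1)\sum_\beta e^{-s\beta}B_\beta .
\]
Here the $B_\beta\in\End(L)$ are symmetric, and only finitely many of the real exponents $\beta$ lie below any bound.
\end{lemma}
\begin{proof}
By \eqref{eq:UG} we have $CU=-\eps(1-P)TU$.
Lemma \ref{lem:S} then gives $S(s)U=KPTU=\iota G$.
Apply $S(2-s)$, and then $P$, to obtain the two identities.
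The second one shows that $\det\Phi$ is not identically zero.
By \eqref{eq:Phi}, the determinant of $(s-1)\Phi(s)$ is thus a non-zero, absolutely convergent Dirichlet series whose exponents tend to infinity.
In a right half-plane its first term dominates, so it can be inverted by a geometric series.
Cramer's rule finishes the proof.
\end{proof}

\subsection{What the spectrum determines}
We quote two results.

The first is the description of the divisor of the Selberg zeta function by Patterson and Perry \cite{PP}, combined with the comparison of multiplicities in \cite{Gu}.
This function is an Euler product that depends only on the complex length spectrum.
Its zeros in $\{\re s<0\}\setminus\Z$ are exactly the resonances in that set, with their multiplicities.
Hence either assumption of Theorem \ref{th:main} implies:
\begin{equation}\tag{$*$}\label{hyp}
X_1\text{ and }X_2\text{ have the same resonances in }\{\re s<0\}\setminus\Z .
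\end{equation}

The second is Borthwick's factorization of the relative scattering determinant \cite[\S7]{Bo}, which extends that of Guillop\'e and Zworski for surfaces \cite{GZ}.
Let $X'$ and $X''$ be convex cocompact hyperbolic $3$-manifolds, possibly disconnected, which are isometric outside compact sets.
Then
\begin{equation}\label{eq:Bo}
\det\big(S_{X'}(s)S_{X''}(s)^{-1}\big)=e^{q(s)}\,\frac{Q_{X'}(2-s)}{Q_{X'}(s)}\,\frac{Q_{X''}(s)}{Q_{X''}(2-s)},
\end{equation}
where $q$ is a polynomial and $Q_{X'}$, $Q_{X''}$ are Hadamard products of finite order over the resonances.

We apply this to $X'=X\sqcup X$ and $X''=Y$.
Define the Fredholm determinants
\[
D(s)=\det(1-P+PT+\eps\Psi T)\quad(\re s>2),\qquad E(s)=\det(1-\eps^2\Psi^2).
\]
By Weyl's law $E$ is entire of finite order.
Since $\cosh^2\pi\lambda-\eps^2=\sin\pi(s-a)\sin\pi(s-b)$, its zeros are the points of $\frac12\pm i\lambda+\Z$ for $\lambda\ne i/2$, listed with multiplicity.

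\begin{lemma}\label{lem:D}
The function $D^2$ extends to a meromorphic function of finite order, and $D(s)^2D(2-s)^2=E(s)^2$.
If $\re s>2$ and $s\notin\Z$, the order of $D$ at $s$ is the multiplicity of $2-s$ as a resonance of $X$.
At integers $k>2$ we have $D(k)=\det\Phi(k)$.
\end{lemma}
\begin{proof}
Factor $K(C/\eps+P)$ out of $S$ and $S_Y$ on the left.
By Lemma \ref{lem:S} and \eqref{eq:SY}, what remains is
\[
1-P+PT+\eps\Psi T\qquad\text{and}\qquad\begin{pmatrix}1-P&P+\eps\Psi\\P+\eps\Psi&1-P\end{pmatrix}.
\]
So the determinant \eqref{eq:Bo} equals $(-1)^{\dim L}D^2/E$.
This and the functional equation of the scattering operators prove the first sentence.
For non-integer $s$ with $\re s>2$, the order of $E$ at $s$ is the multiplicity of $2-s$ as a resonance of $Y$, and $s$ itself is not a resonance of either manifold.
This proves the second sentence.
At an integer $\eps=0$, and the operator $1-P+PT$ is block triangular with diagonal blocks $1$ and $\Phi$.
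\end{proof}

From now on an index $i=1,2$ refers to the manifold $M_i$.

\begin{proposition}\label{prop:first}
Assume \eqref{hyp}. Then
\begin{equation}\label{eq:ratio}
\left(\frac{\det\Phi_1(s)\,\det\Phi_1(2-s)}{\det\Phi_2(s)\,\det\Phi_2(2-s)}\right)^2=\left(\frac{E_1(s)}{E_2(s)}\right)^2 .
\end{equation}
Furthermore, at every large integer $s$, the number $\tr(\Phi^{-1}PT\Psi T\iota)$ is the same for $M_1$ and $M_2$.
\end{proposition}
\begin{proof}
By Lemmas \ref{lem:inverse} and \ref{lem:D}, the function $(D_1/D_2)^2$ has no zeros or poles in some right half-plane.
It has finite order, so by Hadamard's factorization its logarithm grows at most polynomially in a smaller half-plane.
By \eqref{eq:Phi} the same holds for $(\det\Phi_1/\det\Phi_2)^2$.
Both functions are positive for large real $s$, and we take the logarithms that are real there.
These logarithms agree at all large integers, so they are equal by Carlson's theorem.
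Now \eqref{eq:ratio} follows from Lemma \ref{lem:D}.

Let $s$ tend to a fixed large integer.
Then $E=1+O(\eps^2)$, while by Lemma \ref{lem:inverse} and \eqref{eq:UG}
\[
\det\Phi(s)\det\Phi(2-s)=\det(\Phi^{-1}G)^{-1}=1+\eps\tr(\Phi^{-1}PT\Psi T\iota)+O(\eps^2).
\]
It remains to compare the terms of order $\eps$ in \eqref{eq:ratio}.
\end{proof}

\section{Separation of terms}\label{sec:separation}

The identities we will meet mix all orthogeodesics and all eigenvalues of the boundary.
The next lemma takes them apart.
In it, $\lambda$ runs over the set of spectral parameters of $\Sigma_1\sqcup\Sigma_2$ other than $i/2$.

\begin{lemma}\label{lem:sep}
Let $(\tau_j)$ be real numbers, with only finitely many indices $j$ such that $\tau_j$ is below a given bound.
Let $c_j(s,\lambda)$ be polynomials in $s$ of degree at most $m$, whose coefficients are bounded by $A_j(1+|\lambda|)^m$, where $\sum_jA_je^{-s_0\tau_j}<\infty$ for some $s_0$.
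Assume that one of the following holds:
\begin{enumerate}
\item $J_j=H_{\ell_j}$, and the pairs $(\tau_j,\ell_j)$ are distinct;
\item $J_j=H_{\ell_j}H_{\ell'_j}$ with $\ell_j\le\ell'_j$, the triples $(\tau_j,\ell_j,\ell'_j)$ are distinct, and the $c_j$ do not depend on $s$.
\end{enumerate}
Suppose that for all large integers $s$
\[
\sum_je^{-s\tau_j}\sum_\lambda\frac{K(s,\lambda)}{\cosh\pi\lambda}\,J_j(s,\lambda)\,c_j(s,\lambda)=0 .
\]
Then $c_j(\cdot,\lambda)=0$ for every $j$ and every real $\lambda>0$.
\end{lemma}
\begin{proof}
\emph{Step 1: the exponents.}
Write the left hand side as $\sum_\tau e^{-s\tau}f_\tau(s)$, by collecting the indices with $\tau_j=\tau$.
By \eqref{eq:K} and \eqref{eq:H}, the functions $K/(s-1)$ and $H_\ell/(s-1)$ are the Laplace transforms of
\[
e^v\varphi_\lambda(e^v-1)\qquad\text{and}\qquad e^v\varphi_\lambda(x_\ell(1-e^{-v}))\qquad(v\ge0).
\]
These are bounded by $e^v$.
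By \eqref{eq:phi}, each interval $[0,v_0]$ has a convex complex neighbourhood, independent of $\lambda$, on which they are holomorphic and $O(e^{|\lambda|})$.
A convolution of at most three of them is $O(e^{3|\lambda|})$ there.
As $3<\pi$, the sum over $\lambda$ converges uniformly on this neighbourhood.
Division by $s$ corresponds to integration from $0$.
We conclude that
\[
f_\tau(s)=s^{m+3}\int_0^\infty e^{-sv}h_\tau(v)\,dv,
\]
where $h_\tau$ has at most exponential growth and is real-analytic on $[0,\infty)$, the point $0$ included.

Suppose that some $f_\tau$ is non-zero, and take the least such $\tau$.
For real $s>1$ we have $|K|\le1$ and $|H_\ell|\le1$.
The assumed identity therefore forces $f_\tau(s)$ to decay exponentially along the integers.
By Watson's lemma the Taylor series of $h_\tau$ at $0$ vanishes, and so $h_\tau=0$.
This is a contradiction, so every $f_\tau$ is zero.

\emph{Step 2: the eigenvalues.}
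Expanding the integrand of \eqref{eq:H} at $u=0$, we see that $H_\ell(s,\lambda)$ is holomorphic on $\C\setminus\Z$ and is $O(e^{|\lambda|})$ locally uniformly there.
By Stirling's formula $K(s,\lambda)$ stays bounded as $\lambda\to\infty$, locally uniformly in $s$.
So the series $f_\tau$ continues meromorphically to $\C\setminus\Z$, term by term.
Fix $\lambda>0$ and an integer $N\ge0$.
At $s=a-N$ the function $K(s,\lambda)$ has a simple pole, and the terms belonging to other spectral parameters are regular.
Taking the residue, we get
\begin{equation}\label{eq:res}
\sum_{\tau_j=\tau}J_j(a-N,\lambda)\,c_j(a-N,\lambda)=0\qquad(N\ge0).
\end{equation}

\emph{Step 3: the lengths.}
Let $g_N$ be the Gegenbauer polynomial of degree $N$ and index $b$, normalized by $g_N(1)=1$.
Pfaff's transformation, followed by the transformation $z\mapsto1-z$ of a terminating series (see \cite[\S15.8]{DLMF}), gives
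\begin{align*}
H_\ell(a-N,\lambda)&=\frac{(2b)_N}{(b)_N}\,(1-e^{-2\ell})^b\;\hyp(-N,b;2b;1-e^{-2\ell})\\
&=\frac{(2b)_N}{(b)_N}\,(1-e^{-2\ell})^b\,e^{-N\ell}g_N(\cosh\ell).
\end{align*}
The first factor is non-zero and does not depend on $\ell$.
After rescaling the $c_j$, we may thus replace $H_\ell$ by $e^{-N\ell}g_N(\cosh\ell)$ in \eqref{eq:res}.
Since $\re b>0$, Euler's integral applies and reads
\begin{equation}\label{eq:euler}
g_N(\cosh\ell)=\kappa\,(\sinh\ell)^{1-2b}\int_{-\ell}^\ell e^{(N+b)v}(\cosh\ell-\cosh v)^{b-1}\,dv,
\end{equation}
with $\kappa\ne0$ depending only on $b$.
So $e^{-N\ell}g_N(\cosh\ell)$ is the $N$-th moment of a non-zero multiple of the density $((1-u)(u-e^{-2\ell}))^{b-1}$ on $[e^{-2\ell},1]$.
Recall that a compactly supported distribution whose moments all vanish is zero.
Assume now that some $c_j$ in \eqref{eq:res} is non-zero, and discard those that are zero.

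In case (i), note that multiplying the moments by $N$ amounts to applying $h\mapsto-(uh)'$ to the density $h$.
Let $\ell_j$ be the largest length.
Near $u=e^{-2\ell_j}$ only the $j$-th term is present.
It behaves there like a non-zero multiple of $(u-e^{-2\ell_j})^{b-1-\deg c_j}$, because $b\notin\Z$.
This is a contradiction.

In case (ii), let $\ell_*$ be the largest value of $\ell_j+\ell'_j$, and put $y_*=\cosh\ell_*$.
A term with $\ell_j+\ell_j'<\ell_*$ is the moment sequence of a multiplicative convolution, whose support avoids $e^{-2\ell_*}$.
To the other terms we apply Gegenbauer's product formula \cite[\S18.17(ii)]{DLMF}, which holds for $\re b>0$ by analytic continuation in $b$.
It states that $g_N(\cosh\ell)\,g_N(\cosh\ell')$ equals, up to a non-zero factor independent of $N$,
\[
\int_{\cosh(\ell-\ell')}^{\cosh(\ell+\ell')}g_N(y)\,\big[(\cosh(\ell+\ell')-y)(y-\cosh(\ell-\ell'))\big]^{b-1}\,dy .
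\]
Hence the terms with $\ell_j+\ell'_j=\ell_*$ add up to
\[
e^{-N\ell_*}\int_1^{y_*}g_N(y)\,(y_*-y)^{b-1}h(y)\,dy,\qquad h(y)=\sum_jc'_j\,\big(y-\cosh(\ell_j-\ell'_j)\big)_+^{b-1},
\]
with $c'_j\ne0$.
The points $\cosh(\ell_j-\ell'_j)$ are distinct and smaller than $y_*$.
The function $h$ is analytic to the right of the largest of them, and unbounded near it.
So $h$ vanishes to some finite order $n\ge0$ at $y_*$.
By \eqref{eq:euler}, our sum is the moment sequence of a density whose value at $u=e^{v-\ell_*}$ is a non-vanishing factor times
\[
\int_{\cosh v}^{y_*}(y-\cosh v)^{b-1}(y_*-y)^{b-1}(y^2-1)^{\frac12-b}\,h(y)\,dy .
\]
As $v$ decreases to $-\ell_*$, this integral is asymptotic to a non-zero multiple of $(y_*-\cosh v)^{2b+n-1}$, by the beta integral.
So the total density does not vanish near $e^{-2\ell_*}$, which is again a contradiction.
\end{proof}

\section{Null families and commensurability}\label{sec:comm}

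\subsection{Null families}
A \emph{family} is a pair $V=(V_1,V_2)$, where $V_i$ is a linear map from $L_i$ to the distributions on $\Sigma_i$.
It is \emph{finite} if all its values have finite support.
A symbol without index now stands for the pair of the corresponding objects.
A component of $P_\lambda$, $F_\ell$ or $B_\beta$ is zero when $\lambda$, $\ell$ or $\beta$ does not occur for that manifold.
For example $\iota$ is a family and $F_\ell$ is a finite family.
If $W$ has smooth values, put
\[
[V,W]=\sum_{i=1,2}(-1)^i\sum_{\sigma}\frac{(V_i1_\sigma,W_i1_\sigma)}{\area(\sigma)},
\]
where $\sigma$ runs over the components of $\Sigma_i$.
This is a difference of two traces, and $[VA,W]=[V,WA^t]$ for $A\in\End(L_1)\times\End(L_2)$.

We say that a finite family $V$ is \emph{null} if $[V,P_\lambda F_\ell]=0$ for all $\lambda$ and all $\ell$.
The small eigenvalues can be ignored in this definition.

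\begin{lemma}\label{lem:small}
A finite family $V$ is null as soon as $[V,P_\lambda F_\ell]=0$ for all $\ell$ and all real $\lambda>0$.
\end{lemma}
\begin{proof}
Fix $\ell$.
For $k\in C_c^\infty(0,\infty)$, let $I_k$ be the operator given on each boundary plane by the kernel $k(\sinh^2(d(x,y)/2))$.
Its spectral expansion yields
\[
[V,I_kF_\ell]=4\pi\int_0^\infty k(\xi)\sum_\lambda[V,P_\lambda F_\ell]\,\varphi_\lambda(\xi)\,d\xi,
\]
where the sum is finite by assumption.
Since $V$ and $F_\ell$ are finite, the left hand side is zero whenever the support of $k$ avoids a certain closed discrete set.
So the sum vanishes identically.
The functions $\varphi_\lambda$ are linearly independent, and the lemma follows.
\end{proof}

Let $\calA$ be the unital subalgebra of $\End(L_1)\times\End(L_2)$ generated by the $B_\beta$.
It is finite-dimensional, hence closed under inversion, and it is closed under transposition.
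It contains $\Phi(s)^{-1}$ for $\re s$ large.
By analytic continuation it contains all values of $\Phi$, and by Lemma \ref{lem:inverse} it contains $G(s)$.

Next we split $T(s)$ into finite pieces.
Let $v$ be a distribution supported at one point of $\Sigma$, which we lift to $y\in R_e$.
For $w>0$ define $T_w(s)v$ by
\[
(T_w(s)v,g)=\sum_{e'\,:\,w_{e'}(y)=w}\big(v,\ (w_{e'}/w)^s\cdot g\circ\Theta_{e'}\big),
\]
and extend this linearly to all finitely supported distributions.
The sum is finite.
So $T_w(s)v$ has finite support, and it is a polynomial in $s$ whose degree is at most the order of $v$.
By \eqref{eq:T} we have $T(s)v=\sum_ww^s\,T_w(s)v$.

\begin{proposition}\label{prop:null}
Assume \eqref{hyp}.
\begin{enumerate}
\item If $V$ is null, then $VA$ is null for all $A\in\calA$, and $[V,\iota]=0$.
\item Each $F_\ell$ is null.
\item If $V$ is null, then so are $\Delta V$ and $T_w(s)V$, for all $w>0$ and $s\in\C$.
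\end{enumerate}
\end{proposition}
\begin{proof}
We use Lemma \ref{lem:sep} three times, always followed by Lemma \ref{lem:small}.
Its growth conditions hold for the following reasons.
The kernel of $P_\lambda$ and each of its derivatives are polynomially bounded in $\lambda$.
The derivatives of $\log w_{e'}$ and $\Theta_{e'}$ are uniformly bounded.
Finally, the series $\sum w_{e'}(y)^2$, $\sum e^{-2\ell}F_\ell$ and, for large $s_0$, $\sum e^{-s_0\beta}B_\beta$ converge absolutely.

Let $V$ be null.
By Lemmas \ref{lem:S} and \ref{lem:T}(ii) we have $[V,P_\lambda S(s)\iota]=0$ for $\re s>2$.
Analytic continuation gives
\begin{equation}\label{eq:cont}
[V,P_\lambda S(2-s)\iota]=0\qquad\text{for all }\lambda.
\end{equation}

(i) Fix $\lambda>0$.
By Lemma \ref{lem:inverse} and \eqref{eq:UG},
\[
P_\lambda S(2-s)\iota=P_\lambda UG^{-1}=-\frac{\eps}{\cosh\pi\lambda}\,P_\lambda TUG^{-1}.
\]
Divide \eqref{eq:cont} by $\eps$ and let $s$ tend to a large integer.
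At that integer we find
\[
0=[V,P_\lambda T\iota\,\Phi^{-1}]=\sum_{\ell,\beta}e^{-s(\ell+\beta)}H_\ell(s,\lambda)\,[VB_\beta,P_\lambda F_\ell].
\]
Lemma \ref{lem:sep}(i), with coefficients supported on this single $\lambda$, shows that every bracket in the sum vanishes.
So $VB_\beta$ is null, and by iteration $VA$ is null for all $A\in\calA$.
In particular $V\Phi^{-1}$ is null for $s$ large.
By \eqref{eq:Phi} we get $[V,\iota]=[V\Phi^{-1},\iota\Phi]=0$.

(ii) Proposition \ref{prop:first} says that $[\iota\Phi^{-1},KT\Psi T\iota]=0$ at large integers, since $K$ is the identity on $L$.
By Lemma \ref{lem:T}(i) this bracket equals $[T\iota\Phi^{-1},K\Psi T\iota]$.
Expanding it with Lemma \ref{lem:T}(ii), we obtain
\[
\sum_{\beta,\ell,\ell'}e^{-s(\beta+\ell+\ell')}\sum_{\lambda\ne i/2}\frac{K(s,\lambda)}{\cosh\pi\lambda}\,H_\ell(s,\lambda)H_{\ell'}(s,\lambda)\,[F_\ell B_\beta,P_\lambda F_{\ell'}]=0 .
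\]
The last bracket is symmetric in $\ell$ and $\ell'$, because $B_\beta$ and $P_\lambda$ are symmetric.
By Lemma \ref{lem:sep}(ii), every $F_\ell B_\beta$ is null.
Hence $F_\ell\Phi^{-1}$ is null for large $s$, and by (i) so is $F_\ell$.

(iii) The claim for $\Delta V$ is clear.
For $T_w$ we first show that
\begin{equation}\label{eq:two}
[V,P_\lambda T\Psi TU]=0\qquad\text{for all }\lambda .
\end{equation}
By continuity it is enough to do so for generic $s$.
Suppose $\lambda\ne i/2$.
By (i) the family $VG^t$ is null.
So Lemma \ref{lem:inverse} and \eqref{eq:cont} give
\[
[V,P_\lambda U]=[VG^t,P_\lambda S(2-s)\iota]=0 .
\]
Now $U=\iota-\eps\Psi T\iota+\eps^2\Psi T\Psi TU$.
The first term is killed by $P_\lambda$, and the second contributes zero because $V$ is null.
The third gives \eqref{eq:two}.
For $\lambda=i/2$, note that $PT\Psi TU=(\Phi-G)/\eps$ lies in $\calA$.
So \eqref{eq:two} follows from (i) in this case.

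Take for $s$ a large integer, so that $U=\iota$.
Multiply \eqref{eq:two} by $K(s,\lambda)$ and sum over $\lambda$.
By Lemma \ref{lem:T}(i) the result is
\[
0=[V,KT\Psi T\iota]=[TV,K\Psi T\iota].
\]
In expanded form,
\[
\sum_{w,\ell}e^{-s(\ell-\log w)}\sum_{\lambda\ne i/2}\frac{K(s,\lambda)}{\cosh\pi\lambda}\,H_\ell(s,\lambda)\,[T_w(s)V,P_\lambda F_\ell]=0 .
\]
By Lemma \ref{lem:sep}(i), the polynomials $[T_w(s)V,P_\lambda F_\ell]$ vanish identically for $\lambda>0$.
Therefore $T_w(s)V$ is null.
\end{proof}

\subsection{Chains of boundary planes}
A \emph{chain} in $M$ is a sequence $(e_0,\dots,e_k)$ in $\calP$ such that consecutive terms are distinct and $e_k\in\Lambda e_0$.
Its \emph{weight} is the inverse of the area of the component of $\Sigma$ covered by $R_{e_0}$.
Let $\ell$ be the length of the common perpendicular of $R_{e_0}$ and $R_{e_1}$, and let $p\in R_{e_1}$ be its foot.
For $y=y_1\in R_{e_1}$ and $2\le j\le k$ put
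\[
y_j=\Theta_{e_j}(y_{j-1}),\qquad W_j(y)=w_{e_j}(y_{j-1}),\qquad f_j=(W_2\cdots W_j)^{-1}.
\]
The \emph{type} of the chain is $(\ell,W_2(p),\dots,W_k(p))$.
There are finitely many $\Lambda$-orbits of chains of each type.

Let $r_j$ be the reflection in $e_j^\perp$.
By \eqref{eq:theta} we have $y_j+e_j=W_j(y)\,r_j(y_{j-1}+e_{j-1})$.
It follows by induction that
\begin{equation}\label{eq:f}
f_j(y)=-\la y+e_1,u_j\ra,\qquad\text{where }u_j=r_2\cdots r_{j-1}e_j .
\end{equation}
Thus $f=(f_2,\dots,f_k)$ is the restriction of an affine map $e_1^\perp\to\R^{k-1}$.
Any small piece of its image remembers the chain.

\begin{lemma}\label{lem:congruent}
Let $(e_j)$ and $(e'_j)$ be chains with $k+1$ terms in $M_1$ and $M_2$, with associated maps $f$ and $f'$.
Suppose that $e_1,\dots,e_k$ span $\R^{3,1}$, and that $f(O)\subset f'(R_{e'_1})$ for a non-empty open set $O\subset R_{e_1}$.
Then there is $g\in\Isom(\HH^3)$ with $ge_j=e'_j$ for $1\le j\le k$.
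\end{lemma}
\begin{proof}
The vectors $e_1,u_2,\dots,u_k$ have the same span as $e_1,\dots,e_k$.
So $f$ is injective on $e_1^\perp$.
Since $O$ spans $e_1^\perp$ affinely, $f'$ is injective on $e_1'^\perp$ and has the same image as $f$.
Then $g=f'^{-1}f$ is an affine isomorphism $e_1^\perp\to e_1'^\perp$ that sends $O$ into $R_{e'_1}$.

The polynomial $\la gy,gy\ra+1$ vanishes on $O$, so it is a constant multiple of the irreducible polynomial $\la y,y\ra+1$.
The terms of degree one show that $g$ is linear, and the constant terms then show that it is an isometry.
Extend it by $ge_1=e'_1$.
It preserves $\HH^3$, because $gO\subset\HH^3$.
By \eqref{eq:f}, the vector $gu_j-u'_j$ is orthogonal to $g(y+e_1)$ for all $y\in O$, and these vectors span $\R^{3,1}$.
Hence $gu_j=u'_j$, and $ge_j=e'_j$ follows by induction on $j$.
\end{proof}

\begin{proposition}\label{prop:config}
Assume \eqref{hyp}.
For every finite set $\mathcal Q\subset\calP_1$ there is $g\in\Isom(\HH^3)$ with $g\mathcal Q\subset\calP_2$.
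\end{proposition}
\begin{proof}
Choose a chain in $M_1$ such that $e_1,\dots,e_k$ include $\mathcal Q$ and span $\R^{3,1}$.
Let $(\ell,w_2,\dots,w_k)$ be its type.
By Proposition \ref{prop:null},
\[
[\,T_{w_k}(s_k)\cdots T_{w_2}(s_2)\,\Delta^mF_\ell,\ \iota\,]=0
\]
for all $m\ge0$ and all $s_2,\dots,s_k\in\C$.
Written out, this says that
\begin{equation}\label{eq:jets}
\sum\ \text{weight}\cdot\Delta^m\big(W_2^{s_2}\cdots W_k^{s_k}\big)(p)
\end{equation}
is the same for $M_1$ and $M_2$, where the sum runs over the orbits of chains of this type.
Every monomial in $f_2,\dots,f_k$ has the form $W_2^{s_2}\cdots W_k^{s_k}$.
So in \eqref{eq:jets} we may replace this product by $h\circ f$, for any polynomial $h$.

The integral of the real-analytic function $h\circ f$ over the disc of radius $r$ about $p$ is real-analytic in $r$.
Its Taylor coefficients at $r=0$ are universal linear combinations of the numbers $\Delta^m(h\circ f)(p)$, because a rotation-invariant distribution supported at $p$ is a combination of the $\Delta^m\delta_p$.
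Let $N_p$ be the closed unit disc about $p$ in $R_{e_1}$.
It follows that $\sum\text{weight}\cdot\int_{N_p}h\circ f$ is the same for both manifolds.
By the Weierstrass theorem, so is the measure
\[
\sum\ \text{weight}\cdot f_*(\area|_{N_p})
\]
on $\R^{k-1}$.
The weights are positive, so the support of this measure is the union of the sets $f(N_p)$.

In particular, for the chain we chose, $N_p$ is covered by the finitely many closed sets $f^{-1}(f'(N_{p'}))$ that come from chains in $M_2$.
One of them has non-empty interior, and Lemma \ref{lem:congruent} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} and Corollary \ref{cor:rigid}]
We have seen that \eqref{hyp} holds.
Exhaust $\calP_1$ by increasing finite sets $\mathcal Q_n$, and choose $g_n$ with $g_n\mathcal Q_n\subset\calP_2$.
Fix $e\in\mathcal Q_1$ and $o\in R_e$.
The points $g_no$ lie on $\partial\widetilde M_2$.
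After composing $g_n$ with elements of $\Lambda_2$, we may assume that they stay in a compact set.
A subsequence of $(g_n)$ then converges to an isometry $g$, and $g\calP_1\subset\calP_2$ because $\calP_2$ is closed.
The discs $\Omega_e$ with $e\in g\calP_1$ are already dense in the sphere, and the discs of $\calP_2$ are pairwise disjoint.
Hence $g\calP_1=\calP_2$, that is, $g\widetilde M_1=\widetilde M_2$.

The passage to commensurability is standard (compare \cite{Fr}).
The group $\Pi=\Isom(\widetilde M_2)$ is discrete, since it preserves the discrete spanning set $\calP_2$.
It contains $g\Lambda_1g^{-1}$ and $\Lambda_2$.
Both act cocompactly on $\widetilde M_2$, so both have finite index in $\Pi$.
Thus $M_1$ and $M_2$ are finite covers of $\Pi\backslash\widetilde M_2$, and they are commensurable.

By Proposition \ref{prop:null} we have $[F_\ell A,\iota]=0$ for all $\ell$ and all $A\in\calA$.
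By \eqref{eq:Phi} this gives $\tr(\Phi_1A_1)=\tr(\Phi_2A_2)$.
Take $A=\Phi^{n-1}$ for $n\ge0$.
We find that $\dim L_1=\dim L_2$ and $\det\Phi_1=\det\Phi_2$.
Then $E_1^2=E_2^2$ by \eqref{eq:ratio}.
The zeros of $E$ in the strip $0<\re s<1$ give the non-zero eigenvalues of $\Sigma$ with their multiplicities.
So $\Sigma_1$ and $\Sigma_2$ are isospectral.
By Weyl's law they have the same area, and therefore the two covering degrees are equal.
If one of the degrees is $1$, then both manifolds are isometric to $\Pi\backslash\widetilde M_2$, which proves the corollary.
\end{proof}

\section{About generalizations}\label{sec:gen}

The argument needs a boundary.
For a closed manifold there is no scattering operator, and the commensurability question for closed nonarithmetic manifolds is not answered here.
For a general convex cocompact manifold the scattering operator exists, but we have no formula like that of Lemma \ref{lem:S}.

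In higher dimensions the ends of a manifold with geodesic boundary still separate variables.
However, the kernel of the operator $C$ may then contain non-constant eigenfunctions.
Lemma \ref{lem:T}(ii) uses that the elements of this kernel are locally constant, and this is where dimension $3$ matters.

Two refinements of Theorem \ref{th:main} also remain open.
One is to assume only that the real lengths agree; our proof uses the rotation angles to form the Selberg zeta function.
The other is to decide whether $g\Lambda_1g^{-1}$ and $\Lambda_2$ always define the same permutation character of $\Pi$, so that every isospectral pair would come from Sunada's construction.

\end{document}
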